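# Paraunitary completion and compactly supported orthonormal wavelets in several variables

Claude

*Autonomous unpublished manuscript*

## 1. Problems and results

Let $k=\mathbb R$ or $\mathbb C$, and let $\Lambda=k[z_1^{\pm1},\dots,z_n^{\pm1}]$. Put $(\sum f_\alpha z^\alpha)^*=\sum\bar f_\alpha z^{-\alpha}$. On the unit torus $\mathbb T^n$ this is complex conjugation. On matrices, $*$ includes transposition. Let
$$U_m=\{U\in\Lambda^{m\times m}:U^*U=I\}$$
be the group of *paraunitary* matrices. Call $v\in\Lambda^m$ a *unit vector* if $v^*v=1$.

A *dilation* is an integer $n\times n$ matrix $A$ whose eigenvalues have modulus greater than 1. Functions $\psi_i$ are *orthonormal wavelets* for $A$ if the functions $|\det A|^{j/2}\psi_i(A^jx-\alpha)$, with $j\in\mathbb Z$ and $\alpha\in\mathbb Z^n$, form an orthonormal basis of $L^2(\mathbb R^n)$.

**Problem 1 (matrix extension).** Is every unit vector a column of a paraunitary matrix? In particular, does every compactly supported orthonormal scaling function have associated compactly supported orthonormal wavelets? The classical dilation $A=2I$ corresponds to $m=2^n$.

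The answer is known to be yes for $n=1$ [LLS], and it is elementary if $m\le2$ or if $v$ has a zero entry. Skopina [Sk] records the general question as open. In several variables, the known general results give up one of the requirements:

- smooth, non-polynomial unitary completions exist when $2m-1>n$ [Gr];
- invertible, non-unitary polynomial completions exist by the Quillen–Suslin theorem for Laurent polynomials [Sw];
- the construction of Lai [Lai] uses additional generators.

**Problem 2.** Does every dilation admit compactly supported orthonormal wavelets of arbitrarily high smoothness?

Daubechies [D] constructed them for $A=2$, and hence for $2I$. Cohen and Daubechies [CD] studied other matrices. Constructions are known for special dilations, such as certain planar ones with $A^2=\pm2I$ [BW]. For arbitrary dilations, the best results I know are:

- smooth compactly supported tight frames [GR];
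- orthonormal $C^\ell$ wavelets with rapid [B1] or exponential [H] decay;
- orthonormal wavelets with $\hat\psi_i\in C_c^\infty$ and possibly many generators [B2].

In the last result, the minimal number $|\det A|-1$ of generators was attained for $n=2$ in [BS]. The case $n\ge3$ is left open in [B2].

We prove the following.

**Theorem A.** *If $n\le2$ or $m\ge2^n$, every unit vector in $\Lambda^m$ is the first column of a matrix in $U_m$.*

**Corollary B.** *Let $A$ be a dilation with $n\le 2$ or $|\det A|\ge2^n$, for example $A=2I$ in any dimension. Every multiresolution analysis for $A$ with a compactly supported orthonormal scaling function $\varphi$ has $|\det A|-1$ associated compactly supported orthonormal wavelets. They are as smooth as $\varphi$, and real if $\varphi$ is real.*

**Theorem C.** *For every dilation $A$ and every $\ell\in\mathbb N$, there are $|\det A|-1$ real, compactly supported orthonormal wavelets of class $C^\ell$. There are also $|\det A|-1$ real orthonormal wavelets with Fourier transforms in $C_c^\infty$.*

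This settles Problem 2. It settles Problem 1 in the dyadic case in every dimension, and for all $m$ in two variables. I do not settle Problem 1 for $n\ge3$ and $3\le m<2^n$.

**Method.** Problem 1 resembles the construction of $\mu$-bases by Cid-Ruiz [CR], who obtains a basis of a syzygy module by completing a unimodular matrix. Here we need an *orthonormal* basis of the syzygy module
$$v^\perp=\{u\in\Lambda^m:v^*u=0\}.$$
The Quillen–Suslin theorem used in [CR] ignores the Hermitian form. We proceed by cancelling the poles of a rational unitary completion. This uses two classical ideas from quadratic forms: Kneser's neighbouring lattices and Eichler's transformations.

## 2. Preliminaries

If $X^*X=a+a^*$ with $a\ne0$, then
$$T_X=I-XX^*/a^* \tag{1}$$
is unitary over the fraction field. For a unit vector $v\ne e_1$ we may take $X=v-e_1$ and $a=1-v_1$. Then $T_Xe_1=v$.

For a vector $u$ of even length, put $u^\sharp=(u_2^*,-u_1^*,u_4^*,-u_3^*,\dots)$. Then $u^*u^\sharp=0$ and $(u^\sharp)^*u^\sharp=u^*u$.

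Let $\mathfrak{su}_m$ be the real vector space of traceless matrices $\xi$ over $\Lambda$ with $\xi^*=-\xi$. For $i\ne j$ put
$$Y_{ij}(b)=bE_{ij}-b^*E_{ji}.$$
If $b^*=-b$, a constant rotation conjugates $Y_{ij}(b)$ to $b(E_{ii}-E_{jj})$. Hence:

**(F1)** The $Y_{ij}(b)$ and their conjugates by constant rotations generate $\mathfrak{su}_m$ additively.

The matrix $Y=Y_{ij}(cz^\alpha)$ satisfies $Y^3=-|c|^2Y$. Hence:

**(F2)** $\mathfrak{su}_m$ is spanned by matrices $Y$ such that $\exp(tY)\in U_m$ for all real $t$.

The next lemma follows the one-variable results of Pressley–Segal [PS] and Lawton [Law].

**Lemma 1.** *Let $X$ be a smooth, traceless, skew-Hermitian matrix function on $\mathbb T^n$ with Fourier coefficients in $k$. For every $L$, the function $\exp X$ is a $C^L$-limit of elements of $U_m$ having the same $L$-jet as $\exp X$ at $(1,\dots,1)$.*

*Proof.* In the Banach algebra of $C^L$ matrix functions, $X$ is a limit of elements of $\mathfrak{su}_m$. By (F2) and the Lie product formula, there are $V_\nu\in U_m$ of determinant 1 with $V_\nu\to\exp X$.

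The $L$-jets of elements of $\Lambda$ form a finite-dimensional real $*$-algebra. The unitary matrices of determinant 1 over it form a Lie group $G$. Its Lie algebra is the image of $\mathfrak{su}_m$.

Choose $Y_1,\dots,Y_N$ as in (F2) whose jets form a basis of this Lie algebra. The jet of $\Phi(t)=\prod_i\exp(t_iY_i)\in U_m$ is then a chart of $G$ at the identity. For large $\nu$, choose $t_\nu\to0$ such that $\Phi(t_\nu)$ has the same jet as $V_\nu^{-1}\exp X$. The matrices $V_\nu\Phi(t_\nu)$ have the required properties. ∎

## 3. Proof of Theorem A for $n\le2$

It suffices to treat $n=2$. Call the variables $t,z$, and put $r=m-1$.

**A rational completion.** We first find a unitary matrix $T$ over $k(t)[z^{\pm1}]$ with $Te_1=v$, by the usual one-variable argument.

Write $v=\sum_{j=p}^q c_jz^j$ with $c_j\in k(t)^m$ and $c_p,c_q\ne0$. If $q>p$, then $c_q^*c_p=0$. Put $P=c_qc_q^*/(c_q^*c_q)$. Multiplication by the unitary matrix $I-P+z^{-1}P$ decreases $q-p$. When $p=q$, divide by $z^p$ and use (1).

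The coefficients of any such $T$ are rational functions of $t$ that are bounded on $|t|=1$. So they have no poles there.

**Lifting elementary matrices.** Let $\pi\in k[t^{\pm1}]$ be irreducible with no zero on the unit circle. Its residue field $\kappa$ is $\mathbb R$ or $\mathbb C$. We claim that every elementary $r\times r$ matrix over $\Lambda/(\pi)=\kappa[z^{\pm1}]$ lifts to $U_r$.

The polynomials $\pi$ and $\pi^*$ are comaximal. By the Chinese remainder theorem, the elements of $\mathfrak{su}_2$ depending only on $t$ map onto $\mathfrak{sl}_2(\kappa)$. By (F2) in one variable, the image of $U_2$ contains a neighbourhood of the identity in the connected group $SL_2(\kappa)$. It therefore contains all of $SL_2(\kappa)$. Conjugating by $\operatorname{diag}(z^j,1)$ and taking products proves the claim.

**Removing poles.** Identify the span of $e_2,\dots,e_m$ over $K=\operatorname{Frac}\Lambda$ with $K^r$. It contains two projective self-dual lattices,
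$$M=T^{-1}(v^\perp),\qquad N=\Lambda^r.$$
Their localizations at an irreducible $\pi\in\Lambda$ agree unless $\pi$ divides a denominator of $T$ or $T^*$. Those finitely many $\pi$ are of the kind just considered. Choose $T$ to minimize
$$\delta=\sum_\pi\operatorname{length}\big((M_\pi+N_\pi)/N_\pi\big).$$
By self-duality, the term at $\pi^*$ equals the length of $(M_\pi+N_\pi)/M_\pi$.

Suppose $\delta>0$. Then for some $\pi$ there is $g\in N_\pi\setminus\pi N_\pi$ with $g/\pi\in M_\pi$. The ring $\kappa[z^{\pm1}]$ is Euclidean. So elementary matrices move the line spanned by $g\bmod\pi$ to the line spanned by the first basis vector $e$ of $N$. Lift them to $U_r$ and absorb them into $T$. This preserves $\delta$, and now $e/\pi\in M_\pi+N_\pi$.

The matrix $S=\operatorname{diag}(\pi^*/\pi,1,\dots,1)$ is unitary, and $(SN)_\pi=N_\pi+\Lambda_\pi\,e/\pi$. Replacing $N$ by $SN$ leaves $M_\pi+N_\pi$ unchanged. It therefore lowers the term at $\pi$ by one and preserves the term at $\pi^*$. No other term changes. Thus $T(1\oplus S)$ contradicts minimality.

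Hence $\delta=0$, so $M_\pi=N_\pi$ for every $\pi$. Both modules are projective, so $M=N$. All columns of $T$ therefore lie in $\Lambda^m$. ∎

## 4. Tools for $n\ge3$

In Sections 4 and 5 put
$$s=2^{n-1},\qquad r=m-1\ge2^n-1\ge n+4,\qquad \|f\|=\sum_\alpha|f_\alpha|.$$
For an ideal $\mathfrak a$, let $Z(\mathfrak a)\subset(\mathbb C^\times)^n$ be its zero set. A set of negative dimension is empty. By the Nullstellensatz, a vector is unimodular modulo $\mathfrak a$ exactly when it has no zero on $Z(\mathfrak a)$.

We will also use that, by averaging, a self-adjoint element of $(c,c^*)$ has the form $\lambda c+\lambda^*c^*$. The same holds modulo any $*$-invariant ideal.

### 4.1 Constructing paraunitary matrices

**Lemma 2.** *If $p=p^*\in\Lambda$ and $\|p-1\|\le1/s$, then $p=x^*x$ for some $x\in\Lambda^s$.*

*Proof.* Let $p$ be supported in the cube $[-D,D]^n$. Let $\mathcal P$ be the real space of self-adjoint polynomials supported in this cube. Its $2^n$ closed orthants form $s$ opposite pairs $\pm K_1,\dots,\pm K_s$.

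Assign one exponent from each pair $\pm\alpha\ne0$ to an orthant $K_j$ containing it. Assign half the constant term to $K_1$. This gives real-linear maps $h_j$ on $\mathcal P$, with $h_j(f)$ supported in $K_j$, such that
$$f=\sum_j\big(h_j(f)+h_j(f)^*\big),\qquad \sum_j\|h_j(f)\|=\|f\|/2.$$
Since $K_j-K_j\subset[-D,D]^n$, the polynomial $Q(f)=\sum_j h_j(f)^*h_j(f)$ lies in $\mathcal P$. Also $\|Q(f)\|\le\|f\|^2/4$.

Thus $f\mapsto s(p-1)-Q(f)$ maps the ball $\|f\|\le2$ of $\mathcal P$ into itself. By Brouwer's theorem it has a fixed point $f$. Take $x_j=(1+h_j(f))/\sqrt s$. ∎

**Lemma 3.** *For every $f=f^*\in\Lambda$ and $\xi\in\mathfrak{su}_r$, there is $V\in U_r$ with $V\equiv I+f\xi\pmod{f^2}$.*

*Proof.* The $\xi$ for which $V$ exists form an additive group $\mathfrak g$, stable under conjugation by $U_r$. The set $\mathfrak b=\{b:Y_{ij}(b)\in\mathfrak g\}$ is therefore independent of $i\ne j$.

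Diagonal conjugations show that $\mathfrak b$ is stable under multiplication by $cz^\alpha$ for $c\in k$ with $|c|=1$. Adding the conjugates of $Y_{12}(b)$ by the rotations through $\pm\theta$ in the $(2,3)$-plane gives $Y_{12}(2b\cos\theta)$. Hence $\mathfrak b$ is an ideal. It contains $f$, by taking $V=I$.

For small $\varepsilon>0$, Lemma 2 gives $g\in\Lambda^r$ with $g_1=0$ and $g^*g=1-\varepsilon^2f^2$. The vectors $u_\pm=g\pm\varepsilon fe_1$ are unit vectors, and
$$(I-2u_+u_+^*)(I-2u_-u_-^*)\equiv I+4\varepsilon f(e_1g^*-ge_1^*)\pmod{f^2}.$$
So $4\varepsilon\sum_{j\ge2}Y_{1j}(g_j^*)\in\mathfrak g$. Subtracting its conjugate by the sign change of the $j$th coordinate shows that $g_j^*\in\mathfrak b$.

Therefore $1=g^*g+\varepsilon^2f^2\in\mathfrak b$. Now apply (F1). ∎

**Lemma 4.** *Let $a\in\Lambda$ and $x,w\in\Lambda^r$, with $x^*x$ and $w^*w$ in $(a,a^*)$. Suppose a unimodular $u\in\Lambda^r$ satisfies*
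$$u^*u\equiv0,\qquad u^*x\equiv u^*w\equiv1\pmod a.$$
*Then $Ux\equiv w\pmod a$ for some $U\in U_r$.*

*Proof.* Put $p=u^*u\ne0$, and let $\tau=I-2uu^*/p$ be the rational reflection in $u$. Choose $t\in\Lambda^r$ with $u^*t=1$. Put $h=w-x-t\,u^*(w-x)$. Then $u^*h=0$ and $h\equiv w-x\pmod a$.

Let $\xi=\frac12(th^*-ht^*)+\beta I$, where $\beta=-\beta^*$ makes the trace zero. Then
$$\xi u=-h/2+\beta u,\qquad u^*\xi u=\beta p.$$
Lemma 3 gives $V=I+p\eta\in U_r$ with $\eta\equiv\xi\pmod p$. Since $p$ divides $u^*\eta u$, the unitary matrix
$$U'=\tau V\tau=I+p\eta-2\eta uu^*-2uu^*\eta+4\,\frac{u^*\eta u}{p}\,uu^*$$
has entries in $\Lambda$. As $a\mid p$, we get $U'x\equiv w+\lambda u\pmod a$ for some $\lambda\in\Lambda$.

Comparing norms gives $\lambda+\lambda^*\in(a,a^*)$. After changing $\lambda$ by a multiple of $a$, we may therefore assume $\lambda^*=-\lambda$.

Apply Lemma 3 with $f=p^2$ to the traceless part of $-\frac\lambda4tt^*$, obtaining $V'$. The same expansion shows that $U''=\tau V'\tau$ lies in $U_r$ and satisfies $U''\equiv I-\lambda uu^*\pmod p$. Hence $U''U'x\equiv w\pmod a$. ∎

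### 4.2 General position

We use the standard fibre-dimension argument, with parameters in an affine space or in $SO_N$. Suppose that, for each point of an algebraic set $Z$, an algebraic condition has codimension at least $j$ in the complex parameter space. Then, for a general parameter, the condition holds on a subset of $Z$ of dimension at most $\dim Z-j$. General real parameters are dense among real parameters.

For $N\ge3$, the $SO_N(\mathbb C)$-orbit of $\xi\ne0$ is the quadric $\{\eta\ne0:\eta^T\eta=\xi^T\xi\}$. Let $H\subset\mathbb C^N$ be a subspace of codimension $j$. It follows that:

**(G1)** The condition $C\xi\in H$ on $C\in SO_N(\mathbb C)$ has codimension at least $j-1$. It has codimension at least $j$ if $\eta^T\eta$ is not identically zero on $H$, for example if $\dim H>N/2$.

Applying this to coordinate subspaces gives:

**(G2)** If $w\in\Lambda^N$ has no zero on $Z$ and $C\in SO_N(\mathbb R)$ is general, then any $\dim Z+1$ coordinates of $Cw$ have no common zero on $Z$.

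### 4.3 Quadratic equations away from the torus

We use two classical theorems; see [BCR, Chapters 4 and 6].

- **Artin–Lang.** A finitely generated $\mathbb R$-domain with formally real fraction field has an $\mathbb R$-algebra homomorphism to $\mathbb R$.
- **Pfister.** In a field of transcendence degree at most $d$ over $\mathbb R$, every sum of squares is a sum of $2^d$ squares.

The induction below is in the spirit of Mahé's work on levels of rings [M].

**Lemma 5.** *Let $\mathfrak a=\mathfrak a^*$ be an ideal with $Z(\mathfrak a)\cap\mathbb T^n=\emptyset$ and $\dim Z(\mathfrak a)\le d$, where $d\ge-1$. Let $N\ge2^{d+3}-3$, and let $w\in\Lambda^N$ have no zero on $Z(\mathfrak a)$. Then for all $\gamma\in\Lambda$ and $p=p^*\in\Lambda$, there is $u\in\Lambda^N$ with*
$$w^*u\equiv\gamma,\qquad u^*u\equiv p\pmod{\mathfrak a}.$$

*Proof.* The case $d=-1$ is trivial. Let $d\ge0$. Call a polynomial *good* if it vanishes identically on no component of $Z(\mathfrak a)$. Products and adjoints of good polynomials are good.

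*An isotropic vector.* The self-adjoint part $R$ of $(\Lambda/\mathfrak a)\otimes_k\mathbb C$ is a finitely generated real algebra of dimension at most $d$. It has no real point, since such a point would lie in $Z(\mathfrak a)\cap\mathbb T^n$. By the two quoted theorems, $-1$ is a sum of $2^d$ squares in the residue field of each minimal prime.

The same holds in the Artinian localization of $R$ at its minimal primes, because $1+\nu$ is the square of a unit when $\nu$ is nilpotent. Clearing denominators gives self-adjoint complex Laurent polynomials $f_0,\dots,f_{2^d}$ with $f_0$ good and $\sum f_j^2\equiv0\pmod{\mathfrak a}$. If $k=\mathbb C$, put $X=(f_j)$.

If $k=\mathbb R$, first multiply every $f_j$ by the coefficientwise conjugate of $f_0$, so that $f_0$ has real coefficients. Write $f_j=g_j+ih_j$, where $g_j$ and $h_j$ have real coefficients. Then $g_j^*=g_j$ and $h_j^*=-h_j$. Put $X=(g_j+h_j)$, so that $X^*X=\sum(g_j^2-h_j^2)\in\mathfrak a$.

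In both cases, padding with zeros gives $X\in\Lambda^{2^{d+1}}$ with $X^*X\in\mathfrak a$ and with good self-adjoint first entry $f_0$.

*The induction.* Place copies $X_1,X_2$ of $X$ in the first two blocks of $2^{d+1}$ coordinates. There remain $N'\ge2^{d+2}-3\ge d+1$ coordinates.

After a general constant rotation of $w$, its last $N'$ coordinates $w'$ have no common zero on $Z(\mathfrak a)$, and $w^*X_2$ is good. Put
$$b_i=w^*X_i,\qquad y=b_2X_1-b_1X_2,\qquad h=b_2e_1-(w^*e_1)X_2.$$
Then $w^*y=w^*h=0$. Modulo $\mathfrak a$ we have
$$y^*y\equiv0,\qquad h^*y\equiv c:=b_2^*b_2f_0.$$
The element $c$ is self-adjoint and good. So the zero set of $\mathfrak a'=\mathfrak a+(c)$ has dimension at most $d-1$.

By induction there is $u'$, supported on the last $N'$ coordinates, with
$$w^*u'\equiv\gamma,\qquad u'^*u'\equiv p-h^*h\pmod{\mathfrak a'}.$$
Since $w'$ is unimodular modulo $\mathfrak a$, adding an element of $\mathfrak a'\Lambda^{N'}$ to $u'$ makes the first congruence hold modulo $\mathfrak a$.

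Write $p-h^*h-u'^*u'\equiv\lambda c\pmod{\mathfrak a}$ with $\lambda=\lambda^*$. Then $u=h+\frac\lambda2y+u'$ solves both congruences. ∎

## 5. Proof of Theorem A for $n\ge3$

We may replace $v$ by $Uv$ for any $U\in U_m$. Write $v=(v_1,w)$ with $w\in\Lambda^r$, and put $a=1-v_1$.

**Step 1: normalization.** We arrange that $\|v_1\|<1/(2s)$, that $w$ has no zeros, and that $a$ and $a^*$ have no common factor.

By (G2), after a constant rotation, some even number of the coordinates of $w$ have no common zero. Call this subvector $v'$. On $\mathbb T^n$, let $g$ equal $v'^\sharp/(v'^*v')^{1/2}$ in these coordinates and zero in the others. Then $g$ is smooth, has Fourier coefficients in $k$, and satisfies
$$g^*v=0,\qquad g=\exp\!\big(\tfrac\pi2(ge_1^*-e_1g^*)\big)e_1.$$
Convergence in $C^{n+1}$ implies convergence in $\|\cdot\|$. So Lemma 1 gives $U\in U_m$ with $\|(Ue_1)^*v\|<1/(2s)$. Replace $v$ by $U^*v$. By (G2), a further rotation close to the identity makes $w$ free of zeros.

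Finally, replace $v_1$ by $z_1^jv_1$ for a suitable $j$. A common irreducible factor of $1-z_1^jv_1$ and its adjoint divides $q=1-v_1v_1^*$, which has no zero on $\mathbb T^n$. An irreducible factor of $q$ can divide $1-z_1^jv_1$ for at most one $j$. Otherwise it would divide some $z_1^l-1$ with $l\ne0$, and so vanish somewhere on $\mathbb T^n$. Thus all but finitely many $j$ work.

Put $\mathfrak a=(a,a^*)$ and $W=Z(\mathfrak a)$. Then $\dim W\le n-2$ and $W\cap\mathbb T^n=\emptyset$.

**Step 2: two vectors of norm $a+a^*$.** Lemma 2 gives $x'\in\Lambda^s$ with $x'^*x'=1-v_1-v_1^*$. Define vectors in $\Lambda^r$ by
$$x=(1,0,x',0),\qquad \tilde x=(0,1,x'^\sharp,0).$$
The last block has length $N=r-s-2\ge2^{n-1}-3$. We have
$$x^*x=\tilde x^*\tilde x=a+a^*,\qquad x^*\tilde x=0.$$

Apply a general element of $SO_r(\mathbb R)$ to $w$, and put $c_1=w^*x$ and $c_2=w^*\tilde x$. By (G1) and (G2):

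1. The vectors $x,\tilde x,w$ are independent at every point, since $r-3>n$. Hence $u\mapsto(x^*u,\tilde x^*u,w^*u)$ maps $\Lambda^r$ onto $\Lambda^3$.
2. The set $W\cap Z(c_1^*,c_2^*)$ has dimension at most $n-4$. Applying $*$ gives the same bound for $W\cap Z(c_1,c_2)$.
3. If $n\ge4$, the last $N$ coordinates of $w$ have no common zero on $W$, since $N>n-2$.

**Step 3: a vector $u$ for Lemma 4.** Let $\mu=t_0+\sum t_iz_i$ with general real $t_i$. Put
$$c=c_2-\mu c_1,\qquad \mathfrak a'=\mathfrak a+(c,c^*).$$
A point $z\in W$ is not on the torus, so $z\ne z^{-1}$. Thus $\mu(z)$ and $\mu^*(z)$ are independent linear forms in the $t_i$. Where $c_1c_1^*\ne0$, the equations $c=c^*=0$ therefore have codimension two in the parameters. All other points of $Z(\mathfrak a')$ lie in the two sets of property 2. Hence $\dim Z(\mathfrak a')\le n-4$.

The equations
$$x^*u=1,\qquad \tilde x^*u=\mu^*,\qquad w^*u=1,\qquad u^*u=0$$
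have a solution modulo $\mathfrak a'$. For $n=3$ this is trivial, as $\mathfrak a'=\Lambda$. For $n\ge4$, take $u=(1,\mu^*,0,u'')$ and obtain $u''\in\Lambda^N$ from property 3 and Lemma 5 with $d=n-4$.

By property 1, adding an element of $\mathfrak a'\Lambda^r$ to $u$ makes the three linear equations exact. We still have $u^*u\in\mathfrak a'$.

The vector $y=c_2x-c_1\tilde x$ satisfies
$$w^*y=0,\qquad x^*y\in\mathfrak a,\qquad y^*y\in\mathfrak a,\qquad u^*y=c.$$
Replacing $u$ by $u+\lambda y$ changes $u^*u$ by $\lambda c+\lambda^*c^*$ modulo $\mathfrak a$. We can therefore achieve $u^*u\in\mathfrak a$. By property 1 again, adding an element of $\mathfrak a\Lambda^r$ restores $x^*u=w^*u=1$.

Next add $a^*t$ to $u$, with $t\in\mathbb R^r$ general. Since $r-1>n$, the vectors $u$ and $x$ are now independent at every point outside $Z(a^*)$. We retain
$$u^*u\in\mathfrak a,\qquad u^*x\equiv u^*w\equiv1\pmod a.$$
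Write $u^*u\equiv\beta a^*\pmod a$, and replace $u$ by $u-\beta a^*x$. This does not change $u^*$ modulo $a$, and it gives $u^*u\equiv0\pmod a$.

The resulting $u$ has no zero outside $Z(a^*)$, by independence from $x$. It has none on $Z(a^*)$, where $x^*u=1$. So $u$ is unimodular.

Since $w^*w=a+a^*-aa^*\in\mathfrak a$, Lemma 4 gives $U\in U_r$ with $Ux\equiv w\pmod a$.

**Step 4: cancelling the poles.** Put
$$X=v-e_1=(-a,w),\qquad Y=(0,Ux).$$
Then $X^*X=Y^*Y=a+a^*$, and $Y=X+ah$ for some $h\in\Lambda^m$.

Equality of the norms gives $aX^*h\in(a^*)$. Since $a$ and $a^*$ have no common factor, $X^*h=a^*\gamma$ for some $\gamma\in\Lambda$. Thus $X^*Y=a+a^*+aa^*\gamma$. With the unitary matrices (1),
$$
T_XT_Y^*=I-\frac{XX^*}{a^*}-\frac{YY^*}{a}+\frac{X(X^*Y)Y^*}{aa^*}
=I+Xh^*-hY^*+\gamma XY^*.
$$
This unitary matrix has entries in $\Lambda$. Since $T_Y^*e_1=e_1$ and $T_Xe_1=v$, its first column is $v$. ∎

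## 6. Wavelets

Let $m=|\det A|$, $B=A^T$ and $\Gamma=B^{-1}\mathbb Z^n/\mathbb Z^n$. Choose representatives $d_1=0,d_2,\dots,d_m$ of $\mathbb Z^n/A\mathbb Z^n$. Regard functions on $\mathbb T^n$ as $\mathbb Z^n$-periodic functions through $z_j=e^{-2\pi i\xi_j}$.

The polyphase formula
$$h_v(\eta)=m^{-1/2}\sum_j v_j(B\eta)e^{-2\pi i\langle d_j,\eta\rangle}$$
is a bijection between periodic vector functions and periodic scalar functions. It preserves smoothness, polynomiality and reality of Fourier coefficients. Moreover,
$$\sum_{\gamma\in\Gamma}|h_v(\eta+\gamma)|^2=(v^*v)(B\eta),\qquad
v_1(B\eta)=m^{-1/2}\sum_{\gamma\in\Gamma}h_v(\eta+\gamma). \tag{2}$$

We use two standard facts [W, Chapter 5]. Suppose $\varphi$ has orthonormal integer translates and $\hat\varphi(B\eta)=h_v(\eta)\hat\varphi(\eta)$.

- If $\hat\varphi$ is continuous and $\hat\varphi(0)=1$, then $\varphi$ generates a multiresolution analysis.
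- If $\varphi$ generates a multiresolution analysis and $(v,u_2,\dots,u_m)$ is a unitary matrix function, then orthonormal wavelets are given by
$$\hat\psi_j(B\eta)=h_{u_j}(\eta)\hat\varphi(\eta),\qquad 2\le j\le m. \tag{3}$$

If the matrix is polynomial, each $\psi_j$ is a finite linear combination of the functions $\varphi(Ax-\alpha)$.

**Proof of Corollary B.** Up to a constant factor, the refinement coefficients of $\varphi$ are its inner products with the functions $\varphi(Ax-\alpha)$. Only finitely many are nonzero. So $v$ is a unit vector over $\Lambda$, where we take $k=\mathbb R$ if $\varphi$ is real. Apply Theorem A and (3). ∎

**Proof of Theorem C.** Take $k=\mathbb R$.

*A smooth filter.* Choose a norm on $\mathbb R^n$ and $\theta<1$ such that $|B^{-1}\xi|<\theta|\xi|$ for all $\xi\ne0$. Let $g(\xi)=\operatorname{dist}(\xi,\mathbb Z^n)$, and put
$$\Omega=\mathbb Z^n\cup\{\eta:g(\eta)<\theta g(B\eta)\}.$$
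This set is periodic and symmetric. It contains a neighbourhood of $0$, so it is open. It misses a neighbourhood of every nonzero $\gamma\in\Gamma$.

It also meets every coset $\eta+B^{-1}\mathbb Z^n$. Indeed, if $\xi$ is a shortest vector in $B\eta+\mathbb Z^n$, then $B^{-1}\xi\in\Omega$.

Choose a smooth, even, periodic $\chi\ge0$ that is positive exactly on $\Omega$. Put
$$h_0=\chi\Big/\Big(\sum_{\gamma\in\Gamma}\chi(\cdot+\gamma)^2\Big)^{1/2}.$$
Then $h_0$ is smooth, has real Fourier coefficients, and equals 1 near $0$.

By (2), $h_0=h_v$ for a smooth $v$ with $v^*v=1$ and $v_1>0$. With $w=v-v_1e_1$, we have $v=(\exp X)e_1$, where
$$X=\frac{\arccos v_1}{\sqrt{1-v_1^2}}\,(we_1^*-e_1w^*).$$
The scalar factor extends smoothly across $v_1=1$. So $X$ satisfies the hypotheses of Lemma 1.

*A polynomial filter.* Fix $\sigma>\ell+n/2$. Choose $L$ so large that
$$\kappa:=4\theta^{2L}<\|B\|^{-2\sigma}<1,$$
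where $\|B\|$ is the operator norm. By Lemma 1 and Taylor's theorem, for every $\varepsilon>0$ there is $U\in U_m$ such that $h=h_{Ue_1}$ satisfies
$$|h(\eta)-h_0(\eta)|\le\varepsilon\,g(B\eta)^L.$$
In particular, $h(0)=1$ and $h(\gamma)=0$ for nonzero $\gamma\in\Gamma$.

Define a positive operator on periodic functions by
$$(Tf)(B\eta)=\sum_{\gamma\in\Gamma}|h(\eta+\gamma)|^2f(\eta+\gamma).$$
By (2), $T1=1$ and $|h|\le1$. Wherever $h_0(\eta)\ne0$, we have $g(\eta)\le\theta g(B\eta)$. Minkowski's inequality therefore gives
$$(Tg^{2L})^{1/2}\le\big(\theta^L+\varepsilon\sqrt m\,\max g^L\big)\,g^L.$$
For small $\varepsilon$ we obtain
$$Tg^{2L}\le\kappa\,g^{2L}. \tag{4}$$

*Compact support and smoothness.* Put $\hat\varphi(\xi)=\prod_{j\ge1}h(B^{-j}\xi)$. The partial products are bounded by 1 and converge locally uniformly. They are Fourier transforms of real measures supported in one fixed ball. So $\varphi$ is a real, compactly supported distribution.

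For $F=[-\frac12,\frac12)^n$ and continuous periodic $f$, a change of variables gives
$$\int_{B^jF}f(B^{-j}\xi)\prod_{i=1}^j|h(B^{-i}\xi)|^2\,d\xi=\int_FT^jf.$$
Let $Q\subset F$ be a small ball about $0$. The function $g$ is bounded below by a positive constant on $Q\setminus B^{-1}Q$. Taking $f=g^{2L}$ and using (4) gives
$$\int_{B^jQ\setminus B^{j-1}Q}|\hat\varphi|^2\le C\kappa^j.$$
On this shell, $|\xi|\le C\|B\|^j$. By the choice of $L$, $\varphi$ lies in the Sobolev space $H^\sigma$, and hence in $C^\ell$.

*Orthonormality.* The function $\Phi(\xi)=\sum_{\alpha\in\mathbb Z^n}|\hat\varphi(\xi+\alpha)|^2$ is a trigonometric polynomial, and $T\Phi=\Phi$. For a nonzero integer vector $\alpha$, the first $j$ with $B^{-j}\alpha\notin\mathbb Z^n$ gives a zero factor in $\hat\varphi(\alpha)$. Hence $\Phi(0)=1$.

By continuity, for each $\delta>0$ there is $C_\delta$ with $|\Phi-1|\le\delta+C_\delta g^{2L}$. Applying $T^j$ gives
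$$|\Phi-1|\le\delta+C_\delta\kappa^jg^{2L}.$$
Letting $j\to\infty$ and then $\delta\to0$ shows that $\Phi=1$. So the translates of $\varphi$ are orthonormal. The remaining columns of $U$ give, through (3), $m-1$ real, compactly supported orthonormal wavelets of class $C^\ell$.

*The band-limited wavelets.* Now use $h_0$ and $\exp X$ in place of $h$ and $U$. The product defining $\hat\varphi$ is locally finite, so $\hat\varphi$ is smooth. If $\hat\varphi(\xi)\ne0$, then $g(B^{-j}\xi)\le\theta^j\max g$ for all $j$. Write
$$B^{-j}\xi=\alpha_j+\delta_j,\qquad \alpha_j\in\mathbb Z^n,\quad|\delta_j|\le\theta^j\max g.$$
There is $J$, independent of $\xi$, such that the integer vector $\alpha_j-B\alpha_{j+1}=B\delta_{j+1}-\delta_j$ vanishes for all $j\ge J$. Since $\alpha_j=0$ for large $j$, we get $\alpha_J=0$. Thus $\xi=B^J\delta_J$ lies in a fixed bounded set.

So $\hat\varphi\in C_c^\infty$, and $\Phi$ is continuous. Inequality (4) also holds for $h_0$, so the same argument gives $\Phi=1$. Formula (3) gives $m-1$ real orthonormal wavelets with Fourier transforms in $C_c^\infty$. ∎
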